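\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Sym}{\operatorname{Sym}}
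\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\trdeg}{\operatorname{tr.deg}}

\begin{document}

\title[Tsen's theorem for the Fargues--Fontaine curve]{Tsen's theorem for the Fargues--Fontaine curve in positive equal characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The solutions of the Frobenius difference equations $a^{(1)}=t^{m}a$ on the punctured unit disc over a complete algebraically closed field $F$ form the homogeneous coordinate ring of the Fargues--Fontaine curve of $\FF_q((t))$. We prove that the function field of this curve is $(C_1)$, which is the equal characteristic form of a conjecture of Fargues. More generally, we show that a variety without rational points over this field acquires none when $F$ is enlarged. The proof controls inseparability by means of derivations that are regular at every point of the curve.
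\end{abstract}

\maketitle

\section{Introduction}

\subsection{The curve and its function field}
Let $E$ be a nonarchimedean local field with residue field $\FF_q$ of characteristic $p$, and let $F\supseteq\FF_q$ be a complete algebraically closed nonarchimedean field. To this pair Fargues and Fontaine \cite{FF} attach a regular noetherian $E$-scheme $X$ of dimension one. For $E=\FF_q((t))$, its vector bundles had already been classified by Hartl and Pink \cite{HP} in terms of Frobenius difference equations on the punctured unit disc. Although $X$ is not of finite type over a field, it behaves in many ways like a projective curve over an algebraically closed field.

By Tsen's theorem, the function field of a curve over an algebraically closed field is $(C_1)$: every form of degree $d\geq 1$ in more than $d$ variables has a nontrivial zero. For $p$-adic $E$, Fargues \cite{Fargues} proved that the Brauer groups of $X$ and of its function field $K$ vanish, and he conjectured that $K$ is $(C_1)$ (see also the survey \cite{Esnault}). Ansch\"utz \cite{Anschutz} extended the vanishing of the Brauer group of $X$ to $E=\FF_q((t))$, where the same question arises. Further evidence comes from the work of Bartling \cite{Bartling} on the $\ell$-cohomological dimension of $K$ for $\ell\neq p$. These results concern cohomological consequences of the $(C_1)$ property, and they do not provide zeros of arbitrary forms.

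\subsection{Rational points in equal characteristic}
Throughout this paper $E=\FF_q((t))$; we do not treat $p$-adic $E$. Our main result answers the question in this setting, for all $q$ and $F$ (see Corollary~\ref{cor C1}).

\begin{theorem}\label{intro C1}
The function field $K$ of the Fargues--Fontaine curve attached to $\FF_q((t))$ and $F$ is $(C_1)$.
\end{theorem}

Tsen's method turns a form into a system with more unknowns than equations. Here the equations are infinite series involving all $p$-power roots of the unknowns, and truncating them gives only approximate solutions. As $F$ need not be spherically complete, what comes out is a zero over the function field attached to a larger field $F'$. The difficulty is to return from $F'$ to $F$.

In characteristic zero, questions about hypersurfaces of low degree can be reduced to rationally connected varieties by a theorem of Hogadi and Xu \cite{HX}. We know of no such reduction to separably rationally connected varieties in characteristic $p$. We prove instead a descent theorem with no geometric hypothesis (see Theorem~\ref{descent}).

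\begin{theorem}\label{intro descent}
Let $F'$ be a complete algebraically closed extension of $F$, and let $K'$ be the corresponding function field. If a scheme of finite type over $K$ has a $K'$-point, then it has a $K$-point.
\end{theorem}

\subsection{Outline}
A $K'$-point generates a field $L$ between $K$ and $K'$, and it defines a section of any projective model of $L$. Our plan is to enlarge $L$ inside $K'$ until the deformations of this section are unobstructed. The section can then be specialized by Newton's method.

In \S 2 we recall the theory of slopes, introduce regular derivations, and show that a finitely generated field with few regular derivations equals $K$. The enlargement of $L$ is carried out in \S 3, whose main result is Theorem~\ref{free}. We borrow three ideas from the theory of foliations. Integrability is deduced from slopes, as in Miyaoka \cite{Miyaoka}. We divide repeatedly by the positive part of a tangent bundle, as in Shen \cite{Shen}. The resulting formal leaf is shown to be algebraic by a count of the kind used by Hartshorne \cite{Hartshorne}, Bost \cite{Bost} and Bogomolov--McQuillan \cite{BM}. What we add is the construction of a field on which these arguments can be run (Proposition~\ref{exists admissible}), and the proof that the leaf is defined over $K$ (\S\ref{sec definition}). In \S 4 we deduce Theorems~\ref{intro descent} and~\ref{intro C1}.

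\section{Vector bundles and regular derivations}

\subsection{Notation.}
\subsubsection{Table of symbols.}${}$
\\$E:=\FF_q((t))$, with $|t|=1/q$.
\\$F\subseteq F'$: algebraically closed extensions of $\FF_q$, complete for compatible nontrivial absolute values.
\\$B(F):=$ the ring of series $\sum_{i\in\ZZ}a_it^i$ over $F$ converging on the punctured open unit disc.
\\$X,\ X':=$ the curves attached to $F$, $F'$ (see \S\ref{twisting}).
\\$K,\ K':=$ their function fields.
\\$\cO_v,\ \kappa(v):=$ the local ring and residue field at a closed point $v$ of $X'$.
\\$\Fr:=$ the absolute Frobenius of $X'$.

For a multi-index $\alpha$ we write $\alpha<n$ if $0\leq\alpha_i<n$ for all $i$. A tuple $x$ is a \emph{$p$-basis} of a domain $A$ if the monomials $x^\alpha$, $\alpha<p$, form a basis of $A$ over $A^p$.

\subsubsection{Twisting}\label{twisting}
For $a=\sum a_it^i\in B(F)$ put $a^{(1)}:=\sum a_i^qt^i$, and let
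\[
P_m(F):=\{a\in B(F)\mid a^{(1)}=t^ma\},\qquad X:=\Proj\bigoplus_{m\geq0}P_m(F).
\]
The difference equation says that $a_{i-m}=a_i^q$ for all $i$. Hence $P_0(F)=E$, and for $m\geq1$ the \emph{parameters} $a_0,\dots,a_{m-1}$ of $a$ identify $P_m(F)$ additively with the open unit polydisc in $F^m$.

The norm $\|a\|:=\max_i|a_i|q^{-i}$ makes $P_m(F)$ a Banach space over $E$. For $m\geq 1$, a sequence tends to zero if and only if its parameters do. A set is bounded if and only if its parameters are bounded by some $\rho<1$.

\subsubsection{Ultrapowers}
Let $\omega$ be an ultrafilter. The ultrapower $V^\omega$ of a normed space $V$ consists of the bounded families in $V$ modulo those tending to zero along $\omega$. Then $F^\omega$ is a complete algebraically closed extension of $F$. On a bounded subset of $P_m(F)$, the numbers $|a_i|q^{-i}$ tend to zero uniformly as $|i|\to\infty$. Therefore
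\begin{equation}\label{ultra}
P_m(F^\omega)=P_m(F)^\omega,
\end{equation}
compatibly with norms and products.

\subsection{Slopes}
We use the following facts, which apply to $X'$ as well as to $X$.

\begin{theorem}{\rm (Fargues--Fontaine \cite[Thm.~6.5.2, \S 8.2]{FF}, Hartl--Pink \cite{HP})}\label{curve}
\begin{enumerate}
\item[(a)] The scheme $X$ is integral, regular and noetherian of dimension one, and its closed points have algebraically closed residue fields. The closed points are the divisors of the nonzero elements of $P_1(F)$. Giving each of them degree one identifies $\operatorname{Pic}X$ with $\ZZ$. The bundle $\cO(1)$ is ample, and $H^0(\cO(m))=P_m(F)$ for $m\geq 0$.
\item[(b)] Every vector bundle on $X$ is a direct sum of bundles $\cO(\lambda)$, $\lambda\in\QQ$. The bundle $\cO(\lambda)$ is stable of slope $\lambda$, and its formation commutes with extension of $F$. After a finite unramified extension of $E$ it becomes a sum of line bundles of equal degree.
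\item[(c)] We have $H^0(\cO(\lambda))=0$ if and only if $\lambda<0$, and $H^1(\cO(\lambda))=0$ if and only if $\lambda\geq0$.
\end{enumerate}
\end{theorem}

By (b), slopes add in tensor products and in symmetric and exterior powers, and Frobenius pullback multiplies them by $p$. We call a bundle \emph{positive}, \emph{nonnegative}, and so on, if all its slopes are. We write $\cV^{>0}\subseteq\cV^{\geq0}$ for the positive and nonnegative parts of $\cV$. There are no nonzero maps from a positive bundle to a nonpositive one, or from a nonnegative bundle to a negative one.

There is a natural flat morphism $X'\to X$. The zeros on $X'$ of the nonzero elements of $P_1(F)$ are called \emph{classical} points. They are infinite in number, and each has a uniformizer in $K$. From now on, bundles live on $X'$ and subbundles are saturated.

\begin{lemma}\label{modification}
Let $\cV$ be nonnegative, and let $\cV\to\kappa(v)$ be a map which is nonzero on $\cV^{>0}$. Then its kernel is nonnegative. Moreover, nonnegative bundles are globally generated, and $\dim_EH^0(\cV)$ is infinite if $\cV^{>0}\neq0$.
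\end{lemma}

\begin{proof}
Since $\cV/\cV^{>0}$ is trivial, we may assume that $\cV$ is positive. A quotient bundle of the kernel with negative degree would give a nonzero quotient bundle of $\cV$ with degree at most zero. Thus the kernel is nonnegative and its $H^1$ vanishes. So every nonzero map $\cV\to\kappa(v)$ is surjective on global sections, which implies the other assertions.
\end{proof}

\begin{lemma}\label{dcc}
Let $f:\cV_1\to\cV$ be a map of nonnegative bundles which is injective on $H^0$. Then
\[
(\deg\cV_1,\rk\cV_1)\leq(\deg\cV,\rk\cV)
\]
in the lexicographic order. If equality holds, or if $f$ is bijective on $H^0$, then $f$ is an isomorphism.
\end{lemma}

\begin{proof}
The kernel of $f$ is negative, and the saturation of the image has degree at most $\deg\cV$. Hence $\deg\cV_1\leq\deg\cV$, with equality only if $f$ identifies $\cV_1$ with a subbundle. This proves the inequality and settles the case of equality. If $f$ is bijective on $H^0$, then $f$ is surjective by Lemma~\ref{modification}. Its kernel has $H^0=H^1=0$ and so is zero.
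\end{proof}

\begin{lemma}\label{p basis}
The element $t$ is a $p$-basis of the rings of the standard affine open sets of $X$ and $X'$, and hence of $K$, $K'$ and each $\cO_v$.
\end{lemma}

\begin{proof}
An element of such a ring can be written as $a/b^p$ with $a\in P_{pm}$ and $b\in P_m$, where $b$ has no zero on the open set. Now $a=\sum_{i=0}^{p-1}t^ic_i^p$ for unique $c_i\in P_m$, namely $c_i=\sum_ja_{pj+i}^{1/p}t^j$.
\end{proof}

We define $\lambda_i:K'\to K'$ by $a=\sum_{i=0}^{p-1}t^i\lambda_i(a)^p$. These maps preserve $K$ and each $\cO_v$.

\subsection{Regular derivations}
Until the end of \S 3, the letters $L$, $M$, $N$, $C$, $D$ denote fields between $K$ and $K'$, and ``finitely generated'' means over $K$. We put
\[
\cO_{L,v}:=L\cap\cO_v,\qquad \Der(L):=\Der_K(L,K').
\]
By Lemma~\ref{p basis}, the extension $L/K$ is separable and
\begin{equation}\label{KLp}
KL^p=\bigoplus_{i<p}t^iL^p,\qquad \cO_{KL^p,v}=\bigoplus_{i<p}t^i\cO_{L,v}^p.
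\end{equation}

\begin{definition}
A derivation $\delta\in\Der(L)$ is \emph{regular at $v$} if $\delta(\cO_{L,v})\subseteq\cO_v$. We denote by $H(L)$ the $E$-vector space of derivations which are regular at every $v$, and by $\cF_L$ the $\cO_{X'}$-submodule of $\Der(L)$ generated by $H(L)$. An extension $L\subseteq N$ of finitely generated fields is \emph{rigid} if the restriction map $H(N)\to H(L)$ is injective.
\end{definition}

Rigidity is transitive, and the compositum of two rigid extensions of $L$ is rigid over $L$.

We view a bundle $\cV$ as a $K'$-vector space $\cV_\eta$ with lattices $\cV_v$, almost all of which are spanned by one basis. Suppose that $L=K(y)$, where $y=(y_1,\dots,y_n)$ has nonzero entries. Put $y_{i,v}:=y_i$ if $y_i\in\cO_v$, and $y_{i,v}:=y_i^{-1}$ otherwise. Let $\cT_y$ be the bundle with generic fiber $\Der(L)$ and lattices
\[
\cT_{y,v}:=\{\delta\mid \delta(y_{i,v})\in\cO_v\text{ for all }i\}.
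\]
Enlarging $y$ shrinks $\cT_y$, and $H(L)=\bigcap_yH^0(\cT_y)$. By Lemma~\ref{dcc}, applied to the bundles $\cT_y^{\geq0}$, there is a tuple $y$ with $H^0(\cT_y)=H(L)$. We call such a tuple \emph{adapted}. For an adapted tuple, Lemma~\ref{modification} gives
\begin{equation}\label{adapted}
\cF_L=\cT_y^{\geq0},\qquad H^0(\cF_L)=H(L).
\end{equation}

We say that a bundle $\cV$ is \emph{defined over $L$} if $\cV_\eta=K'\otimes_LV$ for a given $L$-vector space $V$, and each $\cV_v$ has a basis in $V$. Let $\cW\subseteq\cV$ be a subbundle of rank $a$, and let $(e_i)$ be such a basis of $\cV_v$. After reordering, $\cW_v$ has a unique basis of the form
\begin{equation}\label{echelon}
e_i+\sum_{j>a}c_{ij}e_j\quad(1\leq i\leq a),\qquad c_{ij}\in\cO_v.
\end{equation}
The field $L(\cW):=L(c_{ij})$ is the field of definition of the subspace $\cW_\eta$, so it does not depend on $v$. Using the embedding $\delta\mapsto(\delta y_i)_i$ and \eqref{echelon}, we see that $\cT_y$ is defined over $K(y)$.

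\begin{lemma}\label{HN}
Let $\cV$ be defined over $L$, and let $\cW$ be $\cV^{>0}$ or $\cV^{\geq0}$. If $N\supseteq L(\cW)$ and $\delta\in H(N)$ vanishes on $L$, then $\delta$ vanishes on $L(\cW)$.
\end{lemma}

\begin{proof}
The operator $\delta\otimes1$ induces an $N$-linear map from $\cW_\eta\cap(N\otimes_LV)$ to $(\cV/\cW)_\eta$. Its matrix in the bases given by \eqref{echelon} is $(\delta c_{ij})$, which is integral at $v$. It therefore defines a map of bundles $\cW\to\cV/\cW$, and any such map is zero.
\end{proof}

\subsection{Fields with few regular derivations}

\begin{proposition}\label{rigidity}
If $L$ is finitely generated and $\dim_EH(L)<\infty$, then $L=K$.
\end{proposition}

\begin{proof}
Choose an adapted tuple $y$ and write $y_i=a_i/b_i$, where $a_i,b_i\in P_{m_i}(F')$ have no common zero. Let $s:=(a_i,b_i)_i$, a point of $V:=\bigoplus_iP_{m_i}(F')^2$. Take generators of the ideal of $y$ over $K$, homogenize them in each variable, and clear denominators. This gives a polynomial map $\Phi$ on $V$, with coefficients in the spaces $P_e(F)$, such that $\Phi(s)=0$.

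We first show that $Z:=\Phi^{-1}(0)$ is totally bounded near $s$. A vector $(\alpha_i,\beta_i)_i$ in $\ker d\Phi_s$ determines a derivation in $H^0(\cT_y)=H(L)$ by
\[
y_i\mapsto(\alpha_ib_i-a_i\beta_i)/b_i^2.
\]
This derivation vanishes only if $(\alpha_i,\beta_i)\in E(a_i,b_i)$ for all $i$. Thus $\ker d\Phi_s$ is finite dimensional. It is the space of global sections of the kernel of a map of bundles. That kernel is nonpositive by Lemma~\ref{modification}, so $\ker d\Phi_s$ does not grow when $F'$ is enlarged.

Let $\pr:V\to\ker d\Phi_s$ be a continuous projection. There is a constant $c$ with
\[
\|h\|\leq c\max\{\|\pr h\|,\|d\Phi_s(h)\|\}\qquad(h\in V).
\]
Otherwise we could find $h_k$ with $|t|<\|h_k\|\leq1$, $\pr h_k\to0$ and $d\Phi_s(h_k)\to0$. For a nonprincipal ultrafilter $\omega$ on $\NN$, the class of $(h_k)$ would lie in the kernel over $(F')^\omega$, by \eqref{ultra}. So $h_k$ would converge along $\omega$ to a nonzero element of $\ker d\Phi_s$ killed by $\pr$, which is absurd.

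For $z,z'\in Z$ within a small distance $\epsilon$ of $s$, Taylor's formula gives $\|d\Phi_s(z-z')\|=O(\epsilon\|z-z'\|)$. Hence $\|z-z'\|\leq c\|\pr(z-z')\|$. As $E$ is locally compact, this neighborhood $Z_\epsilon$ of $s$ in $Z$ is totally bounded.

Now suppose that $L\neq K$, so that some parameter of $s$ lies outside $F$. Adjoin the parameters to $F$ one at a time, each time taking the completed algebraic closure in $F'$. Let $F_0\subsetneq F_1$ be the last proper step, obtained by adjoining the parameter $u$. All parameters of $s$ lie in $F_1$.

If $\xi\in F_0$ and $|\xi|$ is less than the distance from $u$ to $F_0$, then $u\mapsto u+\xi$ defines an isometric $F_0$-automorphism $\sigma_\xi$ of the completion of $F_0(u)$. It tends pointwise to the identity as $\xi\to0$. Approximate the parameters of $s$ closely by elements of a finite separable extension of this completion, generated by $\gamma$, say. By continuity of roots, $\sigma_\xi$ extends to an isometric embedding $F_1\to F_1$ with $\sigma_\xi(\gamma)\to\gamma$ as $\xi\to0$. Since $\sigma_\xi$ fixes the coefficients of $\Phi$, we obtain $\sigma_\xi(s)\in Z_\epsilon$ for all small $\xi$.

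Thus the image of $Z_\epsilon$ under one of the parameter maps contains a translate of a ball of $F_0$. That map is uniformly continuous, and a ball of $F_0$ is not totally bounded. This is a contradiction.
\end{proof}

\section{A freeness theorem}

We call a finitely generated field $L$ \emph{free} if $H(L)$ spans $\Der(L)$ over $K'$. In this section we show that every finitely generated field is contained in a free one.

\subsection{Admissible fields}
Consider the following conditions on a field $M$.
\begin{enumerate}
\item[(A1)] $M$ is the union of a directed family of finitely generated fields $N$ for which $H(M)\to H(N)$ is bijective.
\item[(A2)] $M(\cV^{>0})=M(\cV^{\geq0})=M$ for every bundle $\cV$ defined over $M$.
\end{enumerate}
Under (A1), Lemma~\ref{dcc} identifies $\cF_M$ with $\cF_N$ for every $N$ in the family. In particular $\cF_M$ is a nonnegative bundle, and the elements of $\cF_{M,v}$ are regular at $v$.

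For a subbundle $\cG\subseteq\cF_M$, let $M^{\cG}$ be the field of elements killed by $\cG_\eta$. We call $x_1,\dots,x_g\in\cO_{M,v}$ \emph{coordinates for $\cG$ at $v$} if their differentials form a basis of $\cG_v^\vee$. They can always be chosen among the $y_{i,v}$, for any adapted tuple $y$ of any $N$ in the family.

\begin{definition}
A field $M$ is \emph{admissible} if it satisfies (A1), (A2) and
\begin{enumerate}
\item[(A3)] $M^{\cF_M}=KM^p$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{foliation}
Suppose that $M$ satisfies {\rm(A1)} and {\rm(A2)}, and let $\cG$ be $\cF_M$ or $\cF_M^{>0}$. Let $x$ be coordinates for $\cG$ at $v$, and let $\partial_1,\dots,\partial_g$ be the dual basis of $\cG_v$. Then the $\partial_i$ preserve $M$, commute, and satisfy $\partial_i^p=0$. Moreover,
\begin{equation}\label{taylor}
\cO_{M,v}=\bigoplus_{\alpha<p}x^\alpha\,\cO_{M^{\cG},v}.
\end{equation}
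The same decomposition holds for every subfield which contains $K(x)$ and is stable under the $\partial_i$.
\end{lemma}

\begin{proof}
Let $N$ be a member of the family containing $x$, with adapted tuple $y$. By \eqref{adapted}, $\cG$ is $\cT_y^{\geq0}$ or $\cT_y^{>0}$, so (A2) gives $\partial_i(N)\subseteq M$. Hence $\partial_i$ preserves $M$ and $\cO_{M,v}$. This applies at every point of $X'$.

The Lie bracket, restricted to $N$ and reduced modulo $\cG_\eta$, is $M$-bilinear. It therefore defines a map of bundles $\wedge^2\cG\to\cT_y/\cG$, which vanishes for reasons of slope. So $[\partial_i,\partial_j]|_N$ lies in $\cG_\eta$, and it is zero because it kills $x$. As $N$ is arbitrarily large, the $\partial_i$ commute. The $p$-th power operation now defines a map $\Fr^*\cG\to\cT_y/\cG$, and the same argument gives $\partial_i^p=0$.

Finally, each $a\in M$ is uniquely of the form $\sum_{\alpha<p}x^\alpha a_\alpha$ with $a_\alpha\in M^{\cG}$, where
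\[
a_\alpha=\sum_{\beta<p}\frac{(-x)^\beta}{\alpha!\,\beta!}\,\partial^{\alpha+\beta}a.\qedhere
\]
\end{proof}

\begin{proposition}\label{exists admissible}
Every finitely generated field is contained in an admissible field.
\end{proposition}

\begin{proof}
Among the rigid extensions of the given field, choose $L$ with $(\deg\cF_L,\rk\cF_L)$ minimal. Let $M$ be the union of the directed family of all rigid extensions $N$ of $L$. By Lemma~\ref{dcc}, each map $\cF_N\to\cF_L$ is an isomorphism, which gives (A1). Note that a rigid extension of a member of the family is again a member. A bundle defined over $M$ is defined over some member, so (A2) follows from Lemma~\ref{HN}.

For (A3), put $\cF:=\cF_M$. Let $N_0=K(y)$ be a member of the family, with $y$ adapted. Choose coordinates for $\cF$ in $N_0$ at some point, with dual basis $\partial_i$, and set
\[
N_k:=K(\partial^\alpha y\mid|\alpha|\leq k).
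\]
Then $N_{k+1}$ is the field of definition of the subspace $\cF_\eta\subseteq\Der(N_k)$. By Lemma~\ref{HN} and induction, all $N_k$ are in the family. The sequence is stationary because $\partial_i^p=0$. Hence $M$ is the union of those members $N$ which are stable under the basis of $\cF_\eta$ dual to coordinates in $N$. This stability does not depend on the coordinates, so \eqref{taylor} holds for such an $N$ at every $v$. It suffices to prove that $N^{\cF}\subseteq KM^p$.

Write $N^{\cF}=K(u_1,\dots,u_l)$, and let $N'$ be generated over $N$ by all the $\lambda_i(u_j)$. Then $N^{\cF}\subseteq K{N'}^p$, so we need only show that $N'/N$ is rigid. Let $\delta\in H(N')$ vanish on $N$. By \eqref{KLp}, the formula
\[
\delta^\sharp\Bigl(\sum_it^ia_i^p\Bigr):=\sum_it^i\delta(a_i)^p\qquad(a_i\in N')
\]
defines an element of $H(K{N'}^p)$ which vanishes on $N^p$.

Given $v$, choose coordinates $x$ in $N$ for $\cF$ at $v$. Since $\delta^\sharp(x_i^p)=0$, the restriction of $\delta^\sharp$ to $N^{\cF}$ extends to a derivation of $N$ killing $x$. By \eqref{taylor}, this extension is regular at $v$. Any two extensions differ by an element of $\cF_\eta$. Their common class is therefore a global section of $\cT_{y'}/\cF$, where $y'$ is an adapted tuple of $N$. This bundle is negative, so the extensions lie in $\cF_\eta$. Thus $\delta^\sharp$ vanishes on $N^{\cF}$. This says that $\delta$ kills all the $\lambda_i(u_j)$, and so $\delta=0$.
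\end{proof}

\subsection{Inseparable quotients and the formal leaf}\label{sec leaf}

\begin{proposition}\label{quotient}
Let $M$ be admissible, and put $\cG:=\cF_M^{>0}$ and $M_1:=M^{\cG}$. Then $M_1$ is admissible, and there is an exact sequence
\begin{equation}\label{sequence}
0\to\cF_M/\cG\to\cF_{M_1}\to\Fr^*\cG\to0.
\end{equation}
In coordinates $x$ for $\cG$, the last map is $\delta\mapsto\sum_i\delta(x_i^p)\otimes\partial_i$.
\end{proposition}

\begin{proof}
Let $x$ be coordinates for $\cG$ at $v$. By \eqref{taylor}, we can complete them to coordinates $(x,u)$ for $\cF_M$ with $u$ in $\cO_{M_1,v}$. By (A3), \eqref{KLp} and \eqref{taylor}, the tuple $(t,x,u)$ is a $p$-basis of $\cO_{M,v}$. Hence
\[
\cO_{M_1,v}=\bigoplus_{i,\beta<p}t^iu^\beta\cO_{M,v}^p=\bigoplus_{i,\alpha,\beta<p}t^ix^{p\alpha}u^\beta\cO_{M_1,v}^p.
\]
So the derivations of $M_1$ regular at $v$ form a lattice in $\Der(M_1)$, with basis dual to $d(x^p),du$. One pair $(x,u)$ serves for almost all $v$. These lattices therefore define a bundle $\cF'$ with $H^0(\cF')=H(M_1)$.

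The element $\sum_i\delta(x_i^p)\otimes\partial_i$ pairs with $1\otimes da$ to give $\delta(a^p)$ for every $a\in M$, so it is independent of $x$. Together with restriction of derivations, this gives \eqref{sequence} with $\cF'$ in the middle. Exactness is clear in the bases above. Thus $\cF'$ is nonnegative, hence globally generated, hence equal to $\cF_{M_1}$. Since its generic fiber is $\Der(M_1)$, condition (A3) holds.

For (A1), fix a member $N_0$ of the family for $M$. Then $M_1=KM^p(u)$ is the union of the fields $KN^p(u)$, where $N$ runs over the members containing $N_0$. Suppose that $\delta\in H(KN^p(u))$ vanishes on $KN_0^p(u)$. The maps $a\mapsto\lambda_i(\delta(a^p))$ belong to $H(N)$ and vanish on $N_0$. They are therefore zero, and so $\delta=0$. Thus all the fields $KN^p(u)$ are rigid over $KN_0^p(u)$. By Lemma~\ref{dcc}, the spaces $H(KN^p(u))$ are eventually constant, and then they equal their inverse limit $H(M_1)$.

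For (A2), let $\cV$ be defined over $M_1$, and let $\cW$ be $\cV^{>0}$ or $\cV^{\geq0}$. Then $M_1(\cW)\subseteq M$. By Lemma~\ref{HN}, every global section of $\cG$ kills $M_1(\cW)$. These sections generate $\cG$, so $M_1(\cW)=M_1$.
\end{proof}

Iterating, we obtain admissible fields $M=M_0\supseteq M_1\supseteq\cdots$, all with the same transcendence degree over $K$. The bundles $\cF_j:=\cF_{M_j}$ all have the same rank. Put $\cG_j:=\cF_j^{>0}$.

The map $\cF_j/\cG_j\to\cF_{j+1}/\cG_{j+1}$ is a map of trivial bundles. Its cokernel is therefore a trivial bundle, and by \eqref{sequence} it is a quotient of the positive bundle $\Fr^*\cG_j$. So the map is surjective, and for large $j$ it is an isomorphism. After replacing $M$ by some $M_j$, we may thus assume that
\begin{equation}\label{stable}
\cG_{j+1}\xrightarrow{\ \sim\ }\Fr^*\cG_j\qquad\text{for all }j\geq0.
\end{equation}
We keep this assumption until Theorem~\ref{free}. Put $\cG:=\cG_0$, $g:=\rk\cG$, and
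\[
D:=\bigcap_jM_j,\qquad R:=\varprojlim_jK'\otimes_{M_j}M,\qquad \tau:M\to R,\quad a\mapsto1\otimes a.
\]
The ring $R$ plays the role of the ring of functions on a formal leaf.

From now on ``coordinates'' are coordinates for $\cG$. If $x$ are coordinates at $v$, then by \eqref{stable} the $x_i^{p^j}$ are coordinates for $\cG_j$ at $v$. So \eqref{taylor} gives $\cO_{M,v}=\bigoplus_{\alpha<p^j}x^\alpha\cO_{M_j,v}$. With $z_i:=\tau(x_i)-x_i$, it follows that
\begin{equation}\label{integral}
R=K'[[z_1,\dots,z_g]],\qquad \tau(\cO_{M,v})\subseteq\cO_v[[z]].
\end{equation}
We have $\tau(a)=a+\sum_i\partial_i(a)z_i+\cdots$. Hence, if $\fm$ is the maximal ideal of $R$, then $\fm^k/\fm^{k+1}$ is the generic fiber of $\Sym^k\cG^\vee$. The lattice of this bundle at $v$ is spanned by the monomials in $z$.

\begin{lemma}\label{injective}
The map $K'\otimes_DM\to R$ induced by $\tau$ is injective, and $M/D$ is separable.
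\end{lemma}

\begin{proof}
Let $a_1,\dots,a_l\in M$ be linearly independent over $D$. The dimension of the space of their $M_j$-linear relations is nonincreasing in $j$. Once it is constant, the reduced echelon basis of this space is independent of $j$. Its entries then lie in $D$, so the space is zero. Thus the $1\otimes a_i$ are linearly independent in $K'\otimes_{M_j}M$ for large $j$.

The same argument embeds $\overline{K'}\otimes_DM$ in $\overline{K'}[[z]]$, which proves separability.
\end{proof}

Fix a member $L$ of the family in (A1) for $M$, and an adapted tuple $y$ of $L$. Thus $\cG=\cT_y^{>0}$.

\begin{proposition}\label{algebraic}
We have $\trdeg_DD(y)\leq g$.
\end{proposition}

\begin{proof}
If $g=0$ then $D=M$, so assume $g>0$. Let $\mu>0$ be the least slope of $\cG$, and let $\Delta$ be the sum of the polar divisors of the $y_i$. For $\ell\geq1$, let $\cU$ be the $\cO_{X'}$-submodule of $R$ generated by the $\tau(y^\alpha)$ with $0\leq\alpha_i\leq\ell$. It is a globally generated bundle. By Lemma~\ref{injective},
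\[
\rk\cU\geq(\ell+1)^{\trdeg_DD(y)}.
\]

Let $Y_v$ be the product of those $y_i$ which have a pole at $v$. Then $\cU_v\subseteq\tau(Y_v)^\ell\cO_v[[z]]$ by \eqref{integral}, and $\tau(Y_v)$ has constant term $Y_v$. So if we filter $\cU$ by the powers of $\fm$, its $k$-th graded piece is a subsheaf of $(\Sym^k\cG^\vee)(\ell\Delta)$. Denote the rank of this piece by $\rho_k$. Then
\[
0\leq\deg\cU\leq\sum_k\rho_k(\ell\deg\Delta-k\mu).
\]
Hence the indices $k\leq2\ell\deg\Delta/\mu$ account for at least half of $\rk\cU=\sum_k\rho_k$. Since $\rho_k\leq\binom{k+g-1}{g-1}$, we find that $\rk\cU=O(\ell^g)$.
\end{proof}

\subsection{The field of definition of the leaf}\label{sec definition}
Let $C\subseteq D$ be generated over $K$ by the coefficients of a reduced Gr\"obner basis of the ideal of $y$ over $D$. Our task is to prove that $C=K$.

The fields $C(y)$ and $D$ are linearly disjoint over $C$. By Lemma~\ref{injective} and Proposition~\ref{algebraic}, the map $\tau:K'\otimes_CC(y)\to R$ is injective, and $C(y)/C$ is separable of transcendence degree at most $g$.

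We now take all coordinates $x$ in $L$. Their differentials are linearly independent over $C(y)$ in $\Omega_{C(y)/C}$, so $x$ is a separating transcendence basis of $C(y)/C$. By Hensel's lemma, $\tau$ maps $C(y)$ into $C(y)[[z]]$.

Regard $R$ as a $C(y)$-module through $\tau$. For $\delta\in\Der(C)$, let
\[
\nu_\delta^x:C(y)\to R
\]
be the unique derivation which extends $\delta$ and kills $x$. It depends $K'$-linearly on $\delta$. We use the same notation for a derivation $\delta$ of a larger field. One may think of $\nu_\delta^x$ as the normal vector field along the leaf induced by $\delta$. The next lemma removes its poles.

\begin{lemma}\label{poles}
There is a finitely generated field $\widetilde C\supseteq C$ with the following properties.
\begin{enumerate}
\item[(a)] The kernel of $H(\widetilde C)\to H(C)$ is finite dimensional over $E$.
\item[(b)] At every $v$ there are coordinates $x$ such that $\nu_\delta^x(y_{i,v})\in\cO_v[[z]]$ for all $i$ and all $\delta\in\Der(\widetilde C)$ regular at $v$.
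\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: almost all points.} Fix coordinates $x$ at some point, and let $Q_i\in C[x][Y]$ be an irreducible equation for $y_i$. Then
\[
\tau\Bigl(\frac{\partial Q_i}{\partial Y}(x,y_i)\Bigr)\,\nu_\delta^x(y_i)=-Q_i^\delta(\tau x,\tau y_i),
\]
where $Q_i^\delta$ is obtained by applying $\delta$ to the coefficients in $C$. For $v$ outside a finite set $S$, the tuple $x$ consists of coordinates at $v$, the $y_i$ and the coefficients of the $Q_i$ are integral, and $(\partial Q_i/\partial Y)(x,y_i)$ is a unit. So (b) holds outside $S$ for any $\widetilde C$.

\emph{Step 2: points $v\in S$ with $C\subseteq\cO_v$.} Again (b) holds for any $\widetilde C$. Take any coordinates $x$ at $v$, and put $A:=\cO_{C(y),v}$, so that $\tau(A)\subseteq A[[z]]$. A derivation of $C$ regular at $v$ is an $\cO_v$-linear combination of derivations with values in $C$. We may therefore assume that $\delta(C)\subseteq C$. Extend $\delta|_C$ to a derivation $\tilde\delta$ of $C(y)$ killing $x$. By uniqueness, $\nu_\delta^x=\tau\tilde\delta=\tilde\delta\tau$, where on the right $\tilde\delta$ acts on coefficients. It suffices to show that $\tilde\delta(A)\subseteq A$.

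Let $\kappa$ be the residue field of $A$. Suppose that $G_1/G_2\in A$ with $G_1,G_2\in C[x]$ coprime. Then $G_2(\bar x+z)$ divides $G_1(\bar x+z)$ in $\kappa[[z]]$, hence in $\kappa[z]_{(z)}$. These polynomials are coprime, so $G_2(\bar x)\neq0$. Thus the valuation ring $A\cap C(x)$ is a localization of $C[x]$. As $C(y)/C(x)$ is finite and separable, $A$ is a localization of a finitely generated $C$-algebra.

It follows that the $A$-module generated by $1$ and $\tilde\delta(A)$ is finitely generated. If it is not $A$, it equals $bA$ for some $b=\tilde\delta(a)\notin A$ with $a\in A$. Then $\tau(b)=\tilde\delta\tau(a)$ lies in $bA[[z]]$ and has constant term $b$. Hence $\tau(b^{-1})\in b^{-1}A[[z]]$ has zero image in $\kappa[[z]]$. But $b^{-1}$ is algebraic over $C(x)$, so it divides some nonzero $G\in C[x]$ in $A$. This gives $G(\bar x+z)=0$, a contradiction.

\emph{Step 3: points $v\in S$ with $C\not\subseteq\cO_v$.} Fix coordinates $x$ at $v$. There is a finite dimensional $C$-subspace $U\subseteq C(y)$ which contains the $y_{i,v}$ and satisfies
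\begin{equation}\label{cartier}
U\subseteq\sum_{\alpha<p}x^\alpha\,CU^p,
\end{equation}
where $CU^p$ is the $C$-span of the $p$-th powers. This is a familiar device for algebraic power series (cf.\ \cite{SW}), and we recall the construction. If $(e_i)$ is a basis of $C(y)$ over $C(x)$, then so is $(e_i^p)$. Write $e_i=\sum_jG_{ij}e_j^p/Q$ with $G_{ij},Q\in C[x]$. For $G\in C[x]$ we have
\[
Ge_i/Q=\sum_jGG_{ij}Q^{p-2}(e_j/Q)^p.
\]
So the span $U$ of the $Ge_i/Q$ with $\deg G\leq d$ satisfies \eqref{cartier} for large $d$. It contains the $y_{i,v}$ for suitable $Q$ and $d$.

Put
\[
\Lambda:=\{f\in K'\otimes_CU\mid\tau(f)\in\cO_v[[z]]\}.
\]
Each element of $U$ has a nonzero $C$-multiple in $\cO_v$, so $\Lambda$ spans $K'\otimes_CU$ by \eqref{integral}. Since $K'\otimes_CU$ embeds in $R/\fm^k$ for large $k$, the module $\Lambda$ is an $\cO_v$-lattice.

We claim that there is a \emph{trivial} bundle $\cV$ with generic fiber $K'\otimes_CU$, such that $\cV_v=\Lambda$ and every other lattice of $\cV$ has a basis in $U$. Start by using a fixed basis $(f_i)$ of $U$ at all points other than $v$. Twist at a classical point different from $v$ until $\cV$ is nonnegative. If $\deg\cV>0$, then some dual basis vector $f_i^*$ is nonzero on $\cV^{>0}$. Choose a classical point, different from $v$ and not yet used, at which $f_i^*$ is nonzero on the fiber of $\cV^{>0}$. There replace $f_i$ by $\pi f_i$, where $\pi\in K$ is a uniformizer. The degree drops by one, and the bundle remains nonnegative by Lemma~\ref{modification}. We end with a nonnegative bundle of degree zero, which is trivial.

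Choose an $E$-basis $(b_j)$ of $H^0(\cV)$. We define $\widetilde C$ by adjoining to $C$ the coefficients of the $b_j$ in the basis $(f_i)$, for each of the finitely many points $v$ considered in this step.

\emph{Step 4: verification.} Let $v$ be as in Step 3, and let $\delta\in\Der(\widetilde C)$ be regular at $v$. Extend $\nu_\delta^x$ to the ring $\widetilde C\otimes_CC(y)$ by the Leibniz rule. We show that
\begin{equation}\label{nu integral}
\nu_\delta^x(f)\in\cO_v[[z]]\qquad\text{for all }f\in\Lambda\cap(\widetilde C\otimes_CU).
\end{equation}
By \eqref{cartier} we can write $f=\sum_{\alpha,j}\gamma_{\alpha j}x^\alpha b_j^p$ with $\gamma_{\alpha j}\in\widetilde C$. The $b_j$ form a basis of $\Lambda$, so the reductions of the $\tau(b_j)$ in $\kappa(v)[[z]]$ are linearly independent over $\kappa(v)$. As $\kappa(v)$ is perfect, the same holds for the reductions of the $\tau(x^\alpha b_j^p)$ with $\alpha<p$. Hence all $\gamma_{\alpha j}$ lie in $\cO_v$. Since $\nu_\delta^x$ kills $x$ and all $p$-th powers,
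\[
\nu_\delta^x(f)=\sum_{\alpha,j}\delta(\gamma_{\alpha j})\,\tau(x^\alpha b_j^p).
\]
This proves \eqref{nu integral} and completes the proof of (b).

Finally, let $\delta\in H(\widetilde C)$ vanish on $C$. Then $\nu_\delta^x=\tau\circ(\delta\otimes1)$, so \eqref{nu integral} shows that $(\delta\otimes1)b_j\in\cV_v$. At every other point the lattice has a basis in $U$, and so $(\delta\otimes1)b_j$ is integral there as well. Thus $(\delta\otimes1)b_j$ lies in the finite dimensional space $H^0(\cV)$. These finitely many vectors determine $\delta$, which proves (a).
\end{proof}

\begin{proposition}\label{C is K}
We have $C=K$, and consequently $\trdeg_KL\leq g$.
\end{proposition}

\begin{proof}
Let $\widetilde C$ be as in Lemma~\ref{poles}, and put $\cP:=\cF_{\widetilde C}^{>0}$. We claim that $\nu_\delta^x(L)=0$ for all $\delta\in\cP_\eta$. If not, let $k$ be the largest integer such that $\nu_\delta^x(L)\subseteq\fm^k$ for all $\delta\in\cP_\eta$. Modulo $\fm^{k+1}$, the map $\nu_\delta^x$ is an ordinary derivation of $L$ with values in $\Sym^k\cG_\eta^\vee$. We thus obtain a $K'$-linear map
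\begin{equation}\label{leading}
\cP_\eta\to\bigl(\Sym^k\cG^\vee\otimes(\cT_y/\cG)\bigr)_\eta.
\end{equation}
It is nonzero, because a nonzero derivation killing $x$ does not lie in $\cG_\eta$.

For other coordinates $x'$, with corresponding variables $z'$, we have
\[
\nu_\delta^{x'}=\nu_\delta^x-\sum_i\nu_\delta^x(x_i')\,\frac{\partial}{\partial z_i'}\circ\tau.
\]
Modulo $\fm$, the derivation $(\partial/\partial z_i')\circ\tau$ lies in $\cG_\eta$. Hence neither $k$ nor \eqref{leading} depends on the coordinates. By Lemma~\ref{poles}(b), the map \eqref{leading} is integral at every $v$. It is therefore a nonzero map from a positive bundle to a nonpositive one. This contradiction proves the claim.

Let $G$ belong to the Gr\"obner basis defining $C$, and let $\delta\in\cP_\eta$. Applying $\nu_\delta^x$ to $G(y)=0$ gives $G^\delta(\tau y)=0$. The leading coefficient of $G$ is $1$, so $G^\delta$ involves only standard monomials. Their values at $y$ are linearly independent over $D$, and Lemma~\ref{injective} gives $G^\delta=0$. Thus $\delta$ vanishes on $C$.

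By Lemma~\ref{poles}(a), the space $H^0(\cP)$ is finite dimensional, so $\cP=0$ by Lemma~\ref{modification}. Then $\cF_{\widetilde C}$ is trivial and $H(\widetilde C)$ is finite dimensional. Proposition~\ref{rigidity} yields $\widetilde C=K$.
\end{proof}

\begin{theorem}\label{free}
Every finitely generated extension of $K$ in $K'$ is contained in a free one.
\end{theorem}

\begin{proof}
By Proposition~\ref{exists admissible}, the given field lies in an admissible field $M$. Choose $j$ so that the tower starting at $M_j$ satisfies \eqref{stable}. Proposition~\ref{C is K} applies to every member of the family for $M_j$, and so
\[
\trdeg_KM=\trdeg_KM_j\leq\rk\cF_{M_j}=\rk\cF_M.
\]
Let $N$ be a member of the family for $M$ which contains the given field. Then
\[
\dim_{K'}\Der(N)=\trdeg_KN\leq\rk\cF_M=\rk\cF_N,
\]
so $N$ is free.
\end{proof}

\section{Application to rational points}

\subsection{Smooth models}
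Let $L\subseteq K'$ be free with adapted tuple $y$, so that $\cT_y=\cF_L$. Let $\cY$ be the normalization of the closure of $y$ in a product of projective lines over $X$.

We use two theorems of Kunz \cite{Kunz} on a noetherian domain $A$ which is finite over $A^p$. First, $A$ is excellent. Second, if $A$ is local with fraction field $L$ and residue field $\kappa_A$, then
\begin{equation}\label{kunz}
[L:L^p]=p^{\dim A}\,[\kappa_A:\kappa_A^p].
\]
By Lemma~\ref{p basis} and the first theorem, $X$ is excellent. Hence $\cY$ is projective over $X$. The inclusion $L\subseteq K'$ extends to an $X$-morphism $s:X'\to\cY$.

\begin{lemma}\label{smooth}
The scheme $\cY$ is smooth over $X$ at every point in the image of $s$, and $s^*T_{\cY/X}=\cF_L$.
\end{lemma}

\begin{proof}
Let $A$ be the local ring of $\cY$ at $s(v)$. It contains the $y_{i,v}$ and is dominated by $A':=\cO_{L,v}$. Choose $x_1,\dots,x_r$ among the $y_{i,v}$ so that their differentials form a basis of $\cT_{y,v}^\vee$. They form a separating transcendence basis of $L/K$, and the derivations $\partial/\partial x_i$ preserve $A'$ because $\cT_y=\cF_L$. By \eqref{KLp} and the last formula in the proof of Lemma~\ref{foliation}, the tuple $(t,x)$ is a $p$-basis of $A'$.

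In particular $\kappa_{A'}$ is generated by $\kappa_{A'}^p$ and $\kappa_A$, so $[\kappa_{A'}:\kappa_{A'}^p]\leq[\kappa_A:\kappa_A^p]$. By \eqref{kunz} we get $\dim A\leq\dim A'\leq1$. As $A$ is normal, it is a valuation ring, and so $A=A'$. Hence $\Omega_{\cY/X}$ is free at $s(v)$ with basis $dx_1,\dots,dx_r$. Since $\cY$ is flat over $X$ of relative dimension $r$, the lemma follows.
\end{proof}

\subsection{Descent of rational points}
The specialization argument below is in the spirit of the Jacobian criterion of Fargues and Scholze \cite[\S IV.4]{FS}. We give a direct proof, which requires only nonnegative slopes.

\begin{theorem}\label{descent}
Let $Y$ be a scheme of finite type over $K$. If $Y(K')\neq\varnothing$, then $Y(K)\neq\varnothing$.
\end{theorem}

\begin{proof}
A $K'$-point involves finitely many parameters $u_1,\dots,u_l\in F'$. We may replace $F'$ by the completed algebraic closure of $F(u)$. The $F$-points are dense in Berkovich affine space over $F$ \cite[Prop.~2.1.15]{Berkovich}. So there are an ultrafilter $\omega$ and a bounded family $u^{(i)}\in F^l$ with $\lim_\omega|G(u^{(i)})|=|G(u)|$ for all polynomials $G$ over $F$. The resulting isometric embedding $F(u)\to F^\omega$ extends to $F'$. Thus we may assume that $F'=F^\omega$.

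By Theorem~\ref{free}, the given point is defined over a free field $L$. Let $\cY$ and $s$ be as above. A dense open subset of the generic fiber $\cY_K$ maps to $Y$. It is therefore enough to find a $K$-point in any given dense open subset of $\cY_K$.

Embed $\cY$ in $\PP^n_X$, with ideal sheaf $\mathcal I$. The morphism $s$ is given by an element of $P_m(F')^{n+1}$ without zeros, again denoted by $s$. The bundle $\mathcal L:=\cO_{\PP^n}(1)\otimes\cO_X(1)$ is ample, so there is a presentation
\[
(\mathcal L^{-d'})^{\oplus b'}\to(\mathcal L^{-d})^{\oplus b}\to\mathcal I\to0,\qquad d'\geq d\geq1.
\]
Put $V:=P_m(F)^{n+1}$ and $W:=P_{d(m+1)}(F)^b$. The generators define a polynomial map $\Phi:V\to W$. The relations define a matrix $\Psi(x)$, polynomial in $x\in V$, with $\Psi(x)\Phi(x)=0$. By \eqref{ultra} we have $s\in V^\omega$, and $\Phi(s)=0$.

Pull the presentation back by $s$ and dualize. This shows that the kernel of $\Psi(s)$, as a map of bundles, is the pullback of the normal bundle of $\cY$. By Lemma~\ref{smooth}, the map $d\Phi_s$ sends $\cO(m)^{n+1}$ onto this kernel. Its own kernel is an extension of $\cF_L$ by $\cO$, and so has vanishing $H^1$. Hence
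\[
d\Phi_s(V^\omega)=\{w\in W^\omega\mid\Psi(s)w=0\}.
\]
By the open mapping theorem there is a constant $c$ such that each nonzero $w$ in this closed subspace equals $d\Phi_s(h)$ for some $h$ with $\|h\|<c\|w\|$.

Call $x\in V$ \emph{improvable} if there is an $h\in V$ with
\[
\|h\|\leq c\|\Phi(x)\|,\qquad\|\Phi(x+h)\|\leq\tfrac12\|\Phi(x)\|.
\]
We claim that if a family $(x_i)$ represents $s$, then $x_i$ is improvable for $\omega$-almost all $i$. We may assume that $\Phi(x_i)\neq0$. Write $\Phi(x_i)=t^{n_i}w_i$ with $|t|<\|w_i\|\leq1$, so that $n_i\to\infty$ along $\omega$. The class $w$ of $(w_i)$ is nonzero and satisfies $\Psi(s)w=0$. Let $(h_i)$ represent a preimage $h$ of $w$ as above. Then
\[
\Phi(x_i-t^{n_i}h_i)=t^{n_i}\bigl(w_i-d\Phi_{x_i}(h_i)+O(|t|^{n_i})\bigr),
\]
and the expression in parentheses tends to zero along $\omega$. This proves the claim.

Now fix a family $(s_i)$ representing $s$, and let $B_i\subseteq V$ be the closed ball with center $s_i$ and radius $c\|\Phi(s_i)\|$. Every choice of points $x_i\in B_i$ represents $s$. By the claim, all points of $B_i$ are improvable for $\omega$-almost all $i$. For these $i$, repeated improvement starting from $s_i$ stays in $B_i$ and converges to a zero $s_i'\in B_i$ of $\Phi$.

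The family $(s_i')$ represents $s$, so almost all $s_i'$ are nonzero and define $K$-points of $\cY_K$. Finally, let $G$ be a form with coefficients in some $P_e(F)$ which does not vanish identically on $\cY_K$. Then $G(s)\neq0$, and so $G(s_i')\neq0$ for almost all $i$. Thus these points meet every dense open subset of $\cY_K$.
\end{proof}

\subsection{Proof of Theorem \ref{intro C1}}
It remains to carry out Tsen's count (cf.\ \cite{Lang}) over a larger field.

\begin{proposition}\label{tsen}
Let $f$ be a form over $K$ of degree $d\geq1$ in $n>d$ variables. Let $\omega$ be a nonprincipal ultrafilter on $\NN$, and take $F'=F^\omega$. Then $f$ has a nontrivial zero over $K'$.
\end{proposition}

\begin{proof}
We may assume that the coefficients of $f$ lie in $P_e(F)$ with $e\geq1$. Fix $m>e$, so that $nm>dm+e$, and fix $\rho\in|F^\times|$ with $\rho<1$. Consider the vectors $a\in P_m(F)^n$ whose parameters $u=(u_1,\dots,u_{nm})$ satisfy $\max_i|u_i|\leq\rho$.

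Each of the $dm+e$ parameters of $f(a)$ is an infinite sum of terms
\[
c\,u_{i_1}^{q^{k_1}}\cdots u_{i_d}^{q^{k_d}},\qquad c\in F,\quad k_1,\dots,k_d\in\ZZ.
\]
Such a term is a product of $d+1$ Laurent coefficients whose indices have a fixed sum. These coefficients have absolute value at most $1$, and they tend to zero uniformly in $u$ as the index tends to $-\infty$. So the sums converge uniformly.

Given $\epsilon>0$, truncate the sums with error at most $\epsilon$. Substitute $u_i=\varpi w_i^{q^k}$, where $|\varpi|=\rho$ and $k$ is large. We obtain $dm+e$ polynomials in the $nm$ variables $w_i$, none with a constant term. Let $A$ be the quotient of the Tate algebra $F\langle w\rangle$ by these polynomials. It has positive dimension at the origin, by Krull's theorem.

There is a common zero with $\max_i|w_i|=1$. Otherwise the maximum principle would make every $w_i$ topologically nilpotent in $A$. By successive approximation, finitely many monomials would then span $A$ over $F$, contradicting $\dim A>0$.

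Letting $\epsilon$ tend to zero, we find a sequence $a_j\in P_m(F)^n$ with $f(a_j)\to0$, such that the largest parameter of each $a_j$ has absolute value $\rho$. By \eqref{ultra}, its class is a nonzero solution of $f=0$ in $P_m(F')^n$.
\end{proof}

\begin{corollary}\label{cor C1}
The field $K$ is $(C_1)$. Hence every algebraic extension of $K$ is $(C_1)$ and has trivial Brauer group, and $K$ has cohomological dimension at most one. Every extension of $K$ of transcendence degree $i$ is $(C_{i+1})$.
\end{corollary}

\begin{proof}
Let $Y\subseteq\PP^{n-1}_K$ be defined by a form of degree $d$ with $1\leq d<n$. By Proposition~\ref{tsen} it has a $K'$-point for a suitable $F'$, and by Theorem~\ref{descent} it has a $K$-point. The other assertions hold for every $(C_1)$ field; see \cite{Lang} and \cite[Ch.~II, \S\S 3.2, 4.5]{Serre}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Anschutz} J. Ansch\"utz, \emph{Reductive group schemes over the Fargues--Fontaine curve}, Math. Ann. \textbf{374} (2019), 1219--1260.

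\bibitem{Bartling} S. Bartling, \emph{Sur la cohomologie \'etale de la courbe de Fargues--Fontaine}, arXiv:2206.14253.

\bibitem{Berkovich} V. G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. \textbf{33}, Amer. Math. Soc., 1990.

\bibitem{BM} F. Bogomolov and M. McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation theory in algebraic geometry, Springer, 2016, 21--51.

\bibitem{Bost} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem{Esnault} H. Esnault, \emph{Rational points over $C_1$ fields}, arXiv:2308.08063.

\bibitem{Fargues} L. Fargues, \emph{$G$-torseurs en th\'eorie de Hodge $p$-adique}, Compos. Math. \textbf{156} (2020), 2076--2110.

\bibitem{FF} L. Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

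\bibitem{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem{HP} U. Hartl and R. Pink, \emph{Vector bundles with a Frobenius structure on the punctured unit disc}, Compos. Math. \textbf{140} (2004), 689--716.

\bibitem{Hartshorne} R. Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. (2) \textbf{88} (1968), 403--450.

\bibitem{HX} A. Hogadi and C. Xu, \emph{Degenerations of rationally connected varieties}, Trans. Amer. Math. Soc. \textbf{361} (2009), 3931--3949.

\bibitem{Kunz} E. Kunz, \emph{On Noetherian rings of characteristic $p$}, Amer. J. Math. \textbf{98} (1976), 999--1013.

\bibitem{Lang} S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. (2) \textbf{55} (1952), 373--390.

\bibitem{Miyaoka} Y. Miyaoka, \emph{Deformations of a morphism along a foliation and applications}, in: Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Part 1, Amer. Math. Soc., 1987, 245--268.

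\bibitem{Serre} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem{SW} H. Sharif and C. F. Woodcock, \emph{Algebraic functions over a field of positive characteristic and Hadamard products}, J. London Math. Soc. (2) \textbf{37} (1988), 395--403.

\bibitem{Shen} M. Shen, \emph{Foliations and rational connectedness in positive characteristic}, J. Algebraic Geom. \textbf{19} (2010), 531--553.

\end{thebibliography}

\end{document}
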